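\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Zcal}{\mathcal{Z}}

\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Span}{span}

\title{Order Types Determine Stick Knots and Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Do the orientations of the tetrahedra spanned by the vertices of a polygon
decide how it is knotted?  We prove that they do, answering a question of Las
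Vergnas.  More generally, two point configurations in \(\R^3\) with the same
order type carry ambient isotopic copies of every straight-line graph and of
every connected closed polyhedral surface.  In every dimension, the order type
determines the group and the twisted cohomology of a locally flat polyhedral
knot of codimension two.  Configurations with the same order type cannot in
general be deformed into each other, so the proof works in the dual space of
hyperplanes.  The Fourier--Sato transform turns a homeomorphism of the dual
arrangements into an isomorphism of group rings, and three-manifold topology
turns that isomorphism into an isotopy.
\end{abstract}

\section{Introduction}

Let \(P=(p_1,\ldots,p_N)\) be a labeled configuration in \(\R^3\).  Its
\emph{order type}, also called its chirotope or oriented matroid, is the list
of signs
\[
    \chi_P(i,j,k,l)=\sign\det(p_j-p_i,\;p_k-p_i,\;p_l-p_i).
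\]
Las Vergnas asked whether, for points in general position, the knot type of the
polygon \(p_1p_2\cdots p_Np_1\) depends only on \(\chi_P\); see
\cite[Question 1]{GrosRamirez}.

The two obvious approaches fail.  One cannot simply move one configuration to
the other, because by Mn\"ev's universality theorem the realizations of an
order type may fall into arbitrarily many components \cite{Mnev}.  Nor can one
read off a diagram.  In the projection from a vertex, the order type says which
edges cross and which is on top, but it does not give the order of the crossings
along an edge.

We show that the answer is nevertheless yes.  The results are:
\begin{itemize}
    \item the order type determines the ambient isotopy class of every
    straight-line graph in \(\R^3\), with no general position hypothesis
    (Theorem~\ref{thm:main});
    \item in particular it determines every stick knot and link, including
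    chirality and orientations (Corollary~\ref{cor:knots});
    \item it determines the ambient isotopy class of every connected closed
    polyhedral surface in \(\R^3\) (Corollary~\ref{cor:surfaces});
    \item in \(\R^d\), it determines the group ring, and the cohomology with
    arbitrary local coefficients, of the complement of any embedded complex of
    codimension at least two (Theorem~\ref{thm:transfer}); and
    \item for locally flat knots of codimension two, it determines the knot
    group itself and whether the knot is topologically trivial
    (Theorem~\ref{thm:higher}).
\end{itemize}

The closest earlier result is due to Gros and Ram\'irez Alfons\'in
\cite{GrosRamirez}.  They prove that generic stick knots and spatial graphs are
determined by their \emph{strong geometry}.  This adds to the order type a
second chirotope, that of all planes spanned by the points, and the added signs
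supply the missing order of the crossings.  Our theorem removes that
hypothesis.  Oriented matroids had been used before to detect particular knots
and links on few vertices \cite{RamirezTrefoil,NaimiPavelescu}.  Kolpakov and
Rivin count stick knots by counting the chambers of a family of determinant
walls \cite{KolpakovRivin}.  They propose the order type as an invariant
intermediate between chambers and knot types, and point to universality as the
obstacle to using it.  Corollary~\ref{cor:knots} shows that the knot type map
does factor through order types.  The signs of their smaller wall family do not
suffice, even for hexagons (Remark~\ref{rem:walls}).

Two ingredients of the method come from elsewhere.  The idea of recovering a
knot group from a category of sheaves, first as a group ring and then through
its units, is Shende's.  He used it to prove that the conormal torus is a
complete knot invariant \cite{Shende}.  The Lagrangian
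\(\bigcup\sigma^\perp\times(-C_\sigma)\) of a fan, and the generation of the
corresponding sheaves by polar cones, appear in the work of Fang, Liu, Treumann
and Zaslow on toric varieties \cite{FLTZ}.  The new step is the observation
that, after a Fourier--Sato transform, local constancy off a straight-line
complex becomes a condition that involves only the topology of the dual
arrangement.

\section{Order types and infinitesimal extensions}

Throughout, \(d\ge3\), and \(P=(p_i)\) and \(Q=(q_i)\) are labeled
configurations that affinely span \(\R^d\).  Put
\[
    E=\R^{d+1},\qquad a_i=(1,p_i),\qquad b_i=(1,q_i).
\]
We assume that \(P\) and \(Q\) have the same order type, meaning that
\[
    \sign\det(a_{i_0},\ldots,a_{i_d})=\sign\det(b_{i_0},\ldots,b_{i_d})
\]
for all choices of labels.  Zero signs are allowed.  A prime on an object
defined from \(P\) denotes the same object defined from \(Q\).

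The order type determines the sign vectors of the linear dependences among the
\(a_i\), and also the sign vectors \((\sign\xi(a_i))_i\) of the functionals
\(\xi\in E^*\) \cite[Chapter 3]{BLSWZ}.

Let \(\Sigma\) be an abstract simplicial complex on some of the labels, with the
empty face included, and let \(\Sigma_P\subset\R^d\) be its straight-line image.
The realization fails to be an embedding exactly when some nonzero dependence
has its positive and negative supports both in \(\Sigma\).  Hence \(\Sigma_P\)
is embedded if and only if \(\Sigma_Q\) is.  For the same reason a segment
\(p_ip_j\) misses \(\Sigma_P\) if and only if \(q_iq_j\) misses \(\Sigma_Q\).
From now on \(\Sigma\) is embedded.

For a set \(\sigma\) of labels with linearly independent vectors, write
\[
 \begin{aligned}
    C_\sigma&=\Big\{\textstyle\sum_{i\in\sigma}t_ia_i:t_i\ge0\Big\}\subset E,\\
    O_\sigma&=\{\xi\in E^*:\xi(a_i)>0\text{ for all }i\in\sigma\},\\
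    \sigma^\perp&=\{\xi\in E^*:\xi(a_i)=0\text{ for all }i\in\sigma\}.
 \end{aligned}
\]
The relative interior of \(C_\sigma\) is \(C_\sigma^\circ\).  For the empty set,
\(C_\varnothing=\{0\}\) and \(O_\varnothing=\varnothing^\perp=E^*\).

The next two lemmas are standard in oriented matroid theory \cite{BLSWZ}.

\begin{lemma}[Dual homeomorphism]\label{lem:phi}
There is a homeomorphism \(\varphi:E^*\to E^*\), commuting with positive
dilations, such that \(\sign\varphi(\xi)(b_i)=\sign\xi(a_i)\) for all \(\xi\)
and \(i\).  In particular \(\varphi(O_\sigma)=O'_\sigma\).
\end{lemma}

\begin{proof}
The hyperplanes \(\xi(a_i)=0\) cut \(E^*\) into relatively open pointed cones.
These cells are indexed by their sign vectors, which also determine their
incidences.  Choose a vector in each nonzero cell.  Chains of incident cells
then span simplicial cones that triangulate \(E^*\).  Do the same for \(Q\), and
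map corresponding simplicial cones to each other linearly.  A positive
combination along a chain lies in the largest cell of the chain, so signs are
preserved.
\end{proof}

\begin{lemma}[Lexicographic extension]\label{lem:lex}
Fix labels \(i_0,\ldots,i_m\) and signs \(s_1,\ldots,s_m\).  Adjoin to \(P\) the
point with homogeneous vector
\[
    a_{i_0}+s_1\varepsilon a_{i_1}+\cdots+s_m\varepsilon^m a_{i_m},
\]
and adjoin to \(Q\) the point given by the same expression in the \(b_i\).  For
all sufficiently small \(\varepsilon>0\), the extended configurations have the
same order type.  If \(a_{i_0},\ldots,a_{i_m}\) span \(E\), the new point is
\emph{generic}: it lies in no proper affine subspace spanned by old points.
\end{lemma}

\begin{proof}
The determinant of the new vector with \(d\) old vectors is a polynomial in
\(\varepsilon\) whose coefficients are, up to the signs \(s_t\), old
determinants.  For small \(\varepsilon\) it has the sign of its first nonzero
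coefficient.  If the \(d\) old vectors are independent and the \(a_{i_t}\) span
\(E\), some coefficient is nonzero.
\end{proof}

The new point tends to \(p_{i_0}\) as \(\varepsilon\to0\).  Thus generic points
can be added to both configurations, one after another, as close as we like to
prescribed old points.

\section{Sheaves adapted to a straight-line complex}\label{sec:sheaves}

Let \(k\) be \(\F_2\) or \(\Z\).  We work in bounded derived categories of
sheaves of \(k\)-modules, with no finiteness condition on stalks.  For a module
\(M\) and a locally closed set \(S\), the constant sheaf on \(S\) extended by
zero is \(M_S\).  A complex is \emph{built from} given objects if it lies in the
triangulated subcategory that they generate.  A complex on a vector space is
\emph{conic} if its cohomology sheaves are locally constant on open rays from
the origin.  Such a complex is invariant under positive dilations.

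The microsupport \(\MS(F)\) of a complex on a manifold is a closed subset of the
cotangent bundle, invariant under positive scaling of covectors.  It is defined
locally and projects onto the support of \(F\).  In an exact triangle, the
microsupport of each term lies in the union of the other two
\cite[Section 5.1]{KS}.  We use four further facts from Kashiwara--Schapira.

\begin{itemize}
\item[(S1)] Let \(f\) be a submersion.  The cohomology sheaves of \(F\) are
locally constant on the fibers of \(f\) if and only if every covector in
\(\MS(F)\) annihilates the tangent space of the fiber
\cite[Proposition 5.4.5]{KS}.

\item[(S2)] The Fourier--Sato transform \(T\), whose stalks are
\[
    (TF)_\xi=R\Gamma_c(\{x:\xi(x)\le0\};F),
\]
is an equivalence from conic complexes on \(E\) to conic complexes on \(E^*\)
\cite[Theorem 3.7.9]{KS}.

\item[(S3)] One has \(T(M_{C_\sigma})\cong M_{O_\sigma}\) and
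\(T(k_E)\cong k_{\{0\}}[-d-1]\) \cite[Lemma 3.7.10]{KS}.

\item[(S4)] One has \(\MS(TF)=\{(\xi,-x):(x,\xi)\in\MS(F)\}\)
\cite[Theorem 5.5.5]{KS}.
\end{itemize}

The first isomorphism in (S3) is canonical: by the stalk formula, restriction to
the origin identifies \(T(M_{C_\sigma})\) with the subsheaf \(M_{O_\sigma}\) of
\(T(M_{\{0\}})=M_{E^*}\).  It is therefore natural in \(M\), and for
\(\sigma\subset\tau\) it takes the restriction \(M_{C_\tau}\to M_{C_\sigma}\) to
the inclusion \(M_{O_\tau}\to M_{O_\sigma}\).

Put
\[
    Z=\bigcup_{\sigma\in\Sigma}C_\sigma,\qquad U=E\setminus Z,\qquad
    j:U\hookrightarrow E.
\]
Since \(\Sigma\) is embedded, the set \(U\) and the cones \(C_\sigma^\circ\),
\(\sigma\in\Sigma\), form a stratification of \(E\).  Let \(\Ccal\) be the
category of complexes whose cohomology sheaves are locally constant on each
stratum.  These complexes are conic.  Let \(\Zcal\subset\Ccal\) consist of the
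complexes supported on \(Z\).  The cones are contractible, so induction on the
faces shows that \(\Zcal\) consists exactly of the complexes built from the
sheaves \(M_{C_\sigma}\), \(\sigma\in\Sigma\).

\begin{lemma}[Microsupport criterion]\label{lem:ss}
A conic complex \(F\) on \(E\) lies in \(\Ccal\) if and only if
\[
    \MS(F)\subset(E\times\{0\})\cup
    \bigcup_{\sigma\in\Sigma}C_\sigma\times\sigma^\perp.
\]
\end{lemma}

\begin{proof}
On \(U\), apply (S1) to the map to a point.  Near a point of
\(C_\sigma^\circ\), apply it to the projection \(E\to E/\Span C_\sigma\).  Only
cones \(C_\tau\) with \(\tau\supset\sigma\) meet a small neighborhood of this
point, and in that neighborhood each fiber lies in a single stratum.  So if
\(F\in\Ccal\), the covectors of \(\MS(F)\) at the point lie in \(\sigma^\perp\).
Conversely, the displayed inclusion puts all covectors over the neighborhood in
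\(\sigma^\perp\), because \(\tau^\perp\subset\sigma^\perp\).  Then (S1) gives
local constancy along \(C_\sigma^\circ\).
\end{proof}

\section{The dual arrangement and the transfer functor}

A homeomorphism need not respect microsupports.  We therefore restate
Lemma~\ref{lem:ss} on the dual side in purely topological terms.

\begin{proposition}[Topological criterion]\label{prop:dual}
A conic complex \(F\) on \(E\) lies in \(\Ccal\) if and only if every nonzero
\(\xi\in E^*\) has a neighborhood on which \(TF\) is built from the restrictions
of the sheaves \(M_{O_\sigma}\), \(\sigma\in\Sigma\).
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:ss} and (S4), membership in \(\Ccal\) is equivalent to
\begin{equation}\label{eq:dualss}
    \MS(TF)\subset(\{0\}\times E)\cup
    \bigcup_{\sigma\in\Sigma}\sigma^\perp\times(-C_\sigma).
\end{equation}
This condition is local, is stable under exact triangles, and is vacuous over
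the origin.  By (S3), each \(M_{O_\sigma}\) with \(\sigma\in\Sigma\) satisfies
it.  This proves sufficiency.

Now assume \eqref{eq:dualss} and fix \(\xi\ne0\).  Put
\[
    \Sigma_\xi=\{\sigma\in\Sigma:\xi\in\sigma^\perp\},\qquad
    \Lambda_\xi=\bigcup_{\sigma\in\Sigma_\xi}\sigma^\perp\times(-C_\sigma).
\]
Choose an open ball \(W\) centered at \(\xi\) that misses the origin and every
hyperplane of the arrangement not containing \(\xi\).  Over \(W\), the
microsupport of \(TF\) lies in \(\Lambda_\xi\).  Translate \(\xi\) to the origin.
This changes neither \(\Lambda_\xi\) nor the sets \(O_\sigma\) with
\(\sigma\in\Sigma_\xi\).

Every pair \((\eta,x)\in\Lambda_\xi\) satisfies \(\eta(x)=0\), so the covector
\(x\) annihilates the radial direction at \(\eta\).  By (S1), the cohomology
sheaves of \(TF|_W\) are locally constant on the open radii of \(W\).  Pull
\(TF|_W\) back along a radial diffeomorphism \(E^*\to W\) that is the identity
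near the center.  The result is a conic complex \(H\) on \(E^*\) that agrees
with \(TF\) near the center.

Both \(\MS(H)\) and \(\Lambda_\xi\) are invariant under
\((\eta,x)\mapsto(t\eta,x)\) for \(t>0\).  Hence \(\MS(H)\subset\Lambda_\xi\)
everywhere, including over the center.  By (S4),
\[
    \MS(T^{-1}H)\subset\bigcup_{\sigma\in\Sigma_\xi}C_\sigma\times\sigma^\perp.
\]
Thus \(T^{-1}H\) lies in \(\Ccal\) and is supported on the cones of the
subcomplex \(\Sigma_\xi\).  It is therefore built from the \(M_{C_\sigma}\) with
\(\sigma\in\Sigma_\xi\).  By (S3), \(H\) is built from the corresponding
\(M_{O_\sigma}\).  Restrict to a small ball and translate back.
\end{proof}

Define
\[
    \Phi=T^{-1}\circ\varphi_*\circ T.
\]
This is a \(k\)-linear exact autoequivalence of the conic complexes on \(E\).
Since \(\varphi(O_\sigma)=O'_\sigma\), Proposition~\ref{prop:dual} shows that
\(\Phi\) restricts to an equivalence \(\Ccal\to\Ccal'\).  Moreover, (S3) gives
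\begin{equation}\label{eq:cones}
    \Phi(k_E)\cong k_E,\qquad \Phi(M_{C_\sigma})\cong M_{C'_\sigma}.
\end{equation}
The second isomorphism holds for every independent set \(\sigma\), whether or
not it is a face.  It is natural in \(M\) and commutes with restriction to
smaller cones.  In particular \(\Phi\) carries \(\Zcal\) onto \(\Zcal'\).

Regard \(\R^d\) as an open hemisphere of \(S^d=(E\setminus\{0\})/\R_{>0}\), and
put \(Y=S^d\setminus\Sigma_P\).  Then \(U\cong Y\times\R_{>0}\), so \(U\) and
\(Y\) have the same local systems.  For a nonempty face \(\sigma\), let
\(Y_\sigma\) be the part of \(Y\) in a small ball about an interior point of
that face.  For \(\sigma\subset\tau\) we may take \(Y_\tau\subset Y_\sigma\).
An \emph{edge loop} is a closed path made of segments between points of the
configuration.

\begin{theorem}[Transfer theorem]\label{thm:transfer}
Suppose \(\dim\Sigma\le d-2\), and let \(o\) be a label with
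\(p_o\notin\Sigma_P\).  Put \(G=\pi_1(Y,p_o)\) and \(G'=\pi_1(Y',q_o)\).  There
is an algebra isomorphism \(\theta:k[G]\to k[G']\) with the following
properties.  For a local system \(L\) on \(Y\), let \(\Psi L\) be the local
system on \(Y'\) obtained by transporting its monodromy along \(\theta\).
\begin{itemize}
\item[(a)] For every \(L\), one has \(H^*(Y;L)\cong H^*(Y';\Psi L)\).
\item[(b)] The map \(\theta\) takes the class of each edge loop in \(Y\) based
at \(p_o\) to the class of the edge loop in \(Y'\) with the same labels.
\item[(c)] If \(k=\F_2\), there are isomorphisms
\(\Gamma(Y_\sigma;L)\cong\Gamma(Y'_\sigma;\Psi L)\) for the nonempty faces
\(\sigma\).  They are natural in \(L\) and commute with restriction from
\(Y_\sigma\) to \(Y_\tau\) for \(\sigma\subset\tau\).
\end{itemize}
\end{theorem}

A suitable label \(o\) can always be added by Lemma~\ref{lem:lex}.

\begin{proof}
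Let \(L\) be a complex on \(U\) with locally constant cohomology.  The
stratification is locally a product along each cone, so \(Rj_*L\in\Ccal\).  It
follows that for \(F\in\Ccal\) the first term of the triangle
\[
    R\Gamma_ZF\longrightarrow F\longrightarrow Rj_*j^{-1}F
\]
lies in \(\Zcal\).  Hence the complexes \(Rj_*L\) are exactly the objects of
\(\Ccal\) that receive no nonzero morphism from an object of \(\Zcal\).  This
description is preserved by \(\Phi\).  Since \(Rj_*\) is fully faithful, we
obtain an equivalence \(\Psi\) between complexes with locally constant
cohomology on \(U\) and on \(U'\), with
\[
    \Phi(Rj_*L)\cong Rj'_*\Psi L.
\]

Fix an orientation of \(S^d\).  If \(p_i\notin\Sigma_P\), then
\[
    \RHom(k_{C_{\{i\}}},Rj_*L)\cong R\Gamma_{\{p_i\}}(Y;L)\cong L_{p_i}[-d].
\]
So \eqref{eq:cones} gives natural isomorphisms
\begin{equation}\label{eq:fiber}
    L_{p_i}\cong(\Psi L)_{q_i}.
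\end{equation}
The spaces \(Y\) and \(Y'\) are connected, because \(\Sigma\) has codimension at
least two.  By \eqref{eq:fiber} with \(i=o\), the functor \(\Psi\) restricts to
an equivalence between local systems concentrated in degree zero.  This is an
equivalence from \(k[G]\)-modules to \(k[G']\)-modules that commutes with the
forgetful functors to \(k\)-modules.  An algebra is the endomorphism algebra of
its forgetful functor.  Thus we obtain \(\theta\), and \(\Psi\) is transport
along \(\theta\).

Part (a) follows from \eqref{eq:cones} and the identity
\(H^m(Y;L)=\Hom(k_E,Rj_*L[m])\).

For (b), let \(s=p_ip_l\) be a nondegenerate segment in \(Y\).  Applying
\(\RHom(-,Rj_*L)\) to the restrictions from \(k_{C_{\{i,l\}}}\) to its two rays
gives
\[
    R\Gamma_{\{p_i\}}(Y;L)\longrightarrow R\Gamma_s(Y;L)
    \longleftarrow R\Gamma_{\{p_l\}}(Y;L).
\]
Alexander duality identifies these with the maps on homology with coefficients
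in \(L\) induced by the inclusions of the endpoints in \(s\).  They are
isomorphisms, and the resulting map \(L_{p_i}\to L_{p_l}\) is parallel transport
along \(s\).  By \eqref{eq:cones}, the isomorphisms \eqref{eq:fiber} intertwine
transport along \(p_ip_l\) with transport along \(q_iq_l\).  Composing around an
edge loop proves (b).

For (c), note that \(M_{C_\sigma}\) is the derived direct image of the constant
sheaf on the contractible set \(C_\sigma^\circ\).  The stalk of \(Rj_*L\) at a
point of \(C_\sigma^\circ\) is \(R\Gamma(Y_\sigma;L)\).  Over a field,
adjunction therefore gives
\[
    \Hom(Rj_*L,M_{C_\sigma})\cong\Hom_k(\Gamma(Y_\sigma;L),M).
\]
Under this identification, composing with \(M_{C_\tau}\to M_{C_\sigma}\)
corresponds to precomposing with \(\Gamma(Y_\sigma;L)\to\Gamma(Y_\tau;L)\).  Now
apply \eqref{eq:cones} and Yoneda's lemma in the variable \(M\).
\end{proof}

\section{From the group ring to an isotopy}

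In this section \(d=3\).  It is convenient to treat all graphs at once by
passing to the complete graph, whose complement has a free fundamental group.
That fact is due to Nicholson (see \cite{HuhLee}), and we include its short
proof.

\begin{lemma}[Straight complete graphs]\label{lem:free}
Let \(\Sigma\) be the complete graph on \(n\ge6\) points in general position.
Then \(G\) is free.  For each edge \(e\), the image of \(\pi_1(Y_e)\) is a
maximal infinite cyclic subgroup of \(G\).  For each vertex \(v\), the map
\(\pi_1(Y_v)\to G\) is injective.
\end{lemma}

\begin{proof}
Sweep upward with a height function that separates the vertices.  The group of
the complement below the current level changes only at a vertex.  There it gains
one generator for each ascending edge, and one relation in which each new
generator occurs exactly once.  Every vertex except the highest has an ascending
edge, so its relation merely eliminates a generator.  At the highest vertex, the
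relation says that a large horizontal circle is null-homotopic.  This was
already true, since the circle slides down below the graph.  Thus \(G\) is free.

A meridian of \(e\) has linking number \(\pm1\) with any triangle containing
\(e\).  It is therefore nontrivial and not a proper power.

The group \(\pi_1(Y_v)\) is free of rank \(n-2\).  Fix a vertex \(u\ne v\).  For
\(w,w'\notin\{u,v\}\), the meridian of \(vw\) links the triangle \(uvw'\)
exactly when \(w=w'\).  So the image of \(\pi_1(Y_v)\) maps onto \(\Z^{n-2}\).
This image is a subgroup of a free group and has \(n-2\) generators, so it is
free of rank \(n-2\).  A surjection between free groups of the same finite rank
is injective.
\end{proof}

\begin{theorem}[Reconstruction from the order type]\label{thm:main}
Let \(P\) and \(Q\) be affinely spanning configurations in \(\R^3\) with the
same order type, and let \(\Sigma\) be a graph for which \(\Sigma_P\) is
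embedded.  Then an ambient isotopy of \(\R^3\) carries \(\Sigma_P\) to
\(\Sigma_Q\), taking each vertex and edge to the one with the same labels.
\end{theorem}

\begin{proof}
Use Lemma~\ref{lem:lex} to add, one at a time, a generic point close to each
vertex.  Moving the vertices to these points changes neither isotopy class.  Add
further generic points until there are at least six, and then one more as a base
point.  Discard the original points.  The new configurations are in general
position and have the same order type.  It is thus enough to treat the complete
graph on \(n\ge6\) vertices, with a base point, in general position.

\smallskip
\emph{Step 1: the groups.}
Apply Theorem~\ref{thm:transfer} with \(k=\F_2\).  Free groups are orderable, so
the only units of \(\F_2[G]\) are the elements of \(G\) \cite{Higman}.  The same
holds for \(G'\).  Hence \(\theta\) restricts to a group isomorphism, which we
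use to identify \(G'\) with \(G\).

\smallskip
\emph{Step 2: the peripheral structure.}
For a vertex or edge \(\sigma\), let \(\Omega_\sigma\) be the set of components
of the preimage of \(Y_\sigma\) in the universal cover of \(Y\).  It is a
transitive \(G\)-set.  For \(v\in e\), inclusion gives an equivariant surjection
\(\Omega_e\to\Omega_v\), which we call incidence.  If \(L\) corresponds to the
\(k[G]\)-module \(V\), then
\[
    \Gamma(Y_\sigma;L)=\Hom_{k[G]}(k[\Omega_\sigma],V).
\]
By Theorem~\ref{thm:transfer}(c) and Yoneda's lemma, there are module
isomorphisms
\[
    f_\sigma:k[\Omega_\sigma]\longrightarrow k[\Omega'_\sigma]
\]
that commute with incidence.  We claim that they take basis elements to basis
elements.

For an edge \(e\), write \(\Omega_e=G/A\) and \(\Omega'_e=G/A'\).  By
Lemma~\ref{lem:free}, \(A\) and \(A'\) are maximal cyclic subgroups.  The image
of the coset \(A\) under \(f_e\) is a nonempty finite sum of cosets \(gA'\), and
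this sum is invariant under \(A\).  Each coset in it is therefore fixed by a
subgroup of finite index in \(A\), so that \(A\cap gA'g^{-1}\ne1\).  In a free
group, two maximal cyclic subgroups that meet nontrivially are equal.  Hence
\(gA'g^{-1}=A\).  A maximal cyclic subgroup of a free group is its own
normalizer, so this equation determines the coset \(gA'\).  The sum thus has a
single term.

By equivariance, \(f_e\) is induced by a bijection \(\Omega_e\to\Omega'_e\).
Since incidence is surjective, each \(f_v\) is also induced by a bijection.

\smallskip
\emph{Step 3: the boundary surfaces.}
Take a regular neighborhood of \(\Sigma_P\) and cut it along one meridian disk
for each edge.  The pieces are balls \(B_v\), and the graph meets \(B_v\) in a
cone with apex \(v\).  Let \(X\) be the closure of the complement of the
neighborhood in \(S^3\).  Its boundary is a union of planar surfaces
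\(S_v=B_v\cap X\), glued along meridian circles \(m_e\).

The sets \(\Omega_v\) and \(\Omega_e\) index the lifts of \(S_v\) and \(m_e\) to
the universal cover of \(X\).  By Lemma~\ref{lem:free}, these lifts are
contractible surfaces and lines.  Step 2 matches them equivariantly with the
lifts for \(X'\), preserving incidence.  In particular, matched lifts have the
same stabilizer.

Choose homeomorphisms between matched lines, equivariantly.  A lift of \(S_v\)
now has its boundary mapped onto the boundary of the matched lift of \(S'_v\).
The stabilizer acts freely and the target is contractible, so this boundary map
extends equivariantly.  The quotient map \(S_v\to S'_v\) is an isomorphism on
fundamental groups and a homeomorphism on the boundary.  By Nielsen's theorem
\cite[Theorem 13.1]{Hempel}, such a map is homotopic relative to the boundary to
a homeomorphism.  Gluing gives a PL homeomorphism
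\[
    h:\partial X\longrightarrow\partial X',\qquad
    h(S_v)=S'_v,\quad h(m_e)=m'_e.
\]
By construction, \(h\) lifts to a map between the preimages of the boundaries in
the universal covers.  It therefore takes loops that are null-homotopic in \(X\)
to loops that are null-homotopic in \(X'\).

\smallskip
\emph{Step 4: extension.}
The exterior of a connected graph is irreducible, and \(\pi_1(X)\) is free.
Hence \(X\) is a handlebody \cite[Theorem 5.2]{Hempel}.  Choose disjoint disks
that cut \(X\) into a ball.  By Step 3 and Dehn's lemma, the images of their
boundaries bound disjoint disks in \(X'\).  Extend \(h\) over a regular
neighborhood of \(\partial X\) and the disks.  What remains of \(X'\) is bounded
by a single sphere, so it is a ball, and \(h\) extends over \(X\).

Next extend \(h\) over the meridian disks, and then over the balls \(B_v\), by
coning.  The result is a PL homeomorphism of \(S^3\) that carries \(\Sigma_P\)
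to \(\Sigma_Q\) and preserves all labels.

\smallskip
\emph{Step 5: orientation.}
The order type determines whether a directed edge pierces a flat oriented
triangle, and with which sign.  Corresponding pairs of disjoint oriented
triangles in \(\Sigma_P\) and \(\Sigma_Q\) therefore have equal linking numbers.
By the Conway--Gordon--Sachs theorem, every spatial complete graph on six
vertices contains two triangles with odd linking number \cite{ConwayGordon}.  An
orientation-reversing homeomorphism would change the sign of that number.  So
\(h\) preserves orientation and is isotopic to the identity.  Finally, graphs in
\(\R^3\) that are ambient isotopic in \(S^3\) are ambient isotopic in \(\R^3\).
\end{proof}

\begin{corollary}[Las Vergnas's question]\label{cor:knots}
The oriented knot type of a polygon in \(\R^3\) depends only on the order type
of its labeled vertices.  The same holds for polygonal links with ordered,
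oriented components.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to a disjoint union of cycles.  If the vertices do
not span \(\R^3\), all the signs vanish and the link is planar, hence trivial.
\end{proof}

\begin{corollary}[Polyhedral surfaces]\label{cor:surfaces}
Let \(P\) and \(Q\) have the same order type in \(\R^3\), and let \(\Sigma\) be
a connected closed triangulated surface for which \(\Sigma_P\) is embedded.
Then \(\Sigma_P\) and \(\Sigma_Q\) are ambient isotopic.
\end{corollary}

\begin{proof}
Use Lemma~\ref{lem:lex}, with positive signs, to add a point in the interior of
each edge and each triangle.  The new points span a subdivided straight-line
copy of the trivalent dual graph \(D\) on each surface.  By
Theorem~\ref{thm:main}, after an ambient PL isotopy the two surfaces contain the
same copy of \(D\).  This graph cuts both surfaces into disks with the same
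boundary cycles.

Decompose a regular neighborhood of \(D\) into balls \(B_v\) as in Step 3, and
arrange that each surface meets each ball in a cone.  Each surface then meets
the pair of pants \(S_v\) in three arcs, one joining each pair of boundary
circles.  These arcs are matched across the meridians in the same way for both
surfaces, since the face cycles agree.  So, up to isotopy, the two ribbons
around \(D\) differ by an integer number \(t_e\) of full twists along each edge
\(e\).

For a face cycle \(c\), both of the corresponding ribbon boundary curves bound
disks in the exterior of \(D\).  Their difference \(\sum_{e\in c}\pm t_em_e\) is
thus null-homologous there, and has linking number zero with every cycle of
\(D\).  The other face cycle through an edge \(e\in c\) shares no other edge
with \(c\), because \(\Sigma\) is simplicial.  Linking with that cycle gives
\(t_e=0\).

The surfaces can therefore be made to agree near \(D\).  The remaining parts are
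two systems of disjoint disks with the same boundary in the exterior of \(D\).
That exterior is irreducible, so the two systems are isotopic relative to their
boundary.
\end{proof}

\begin{remark}[Edge-pair signs do not suffice]\label{rem:walls}
The determinant walls of \cite{KolpakovRivin} record only the signs
\(\chi_P(i,i+1,l,l+1)\).  These do not determine the knot.  Fix a small
\(\delta>0\), and for \(i\) modulo \(6\) put
\[
    p_i=(\cos t_i,\sin t_i,(-1)^i),\qquad
    t_{i+1}-t_i=\tfrac{2\pi}3+(-1)^i\delta.
\]
As in the construction of torus knots in \cite{AdamsStick}, the edges lie
alternately on two hyperboloid annuli whose union is an unknotted torus.  The
hexagon has winding numbers \(2\) and \(3\) on that torus, so it is a trefoil.

Define \(q_i\) by replacing \(t_i\) with \(i\pi-t_i\).  This hexagon projects to
a convex one and is unknotted.  However, \(b_i=(-1)^iJa_i\), where
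\[
    J(x_0,x_1,x_2,x_3)=(x_3,x_1,-x_2,x_0),\qquad \det J=1.
\]
Hence \(\det(a_i,a_{i+1},a_l,a_{l+1})=\det(b_i,b_{i+1},b_l,b_{l+1})\) for all
\(i\) and \(l\).  To get an example in general position, perturb the \(a_i\) and
keep \(b_i\) a positive multiple of \((-1)^iJa_i\).
\end{remark}

\section{A higher-dimensional refinement}

For \(d\ge4\), the group ring of a knot group can have nontrivial units, so the
argument of Step 1 is not available.  We use edge loops in its place.  Local
flatness is meant in the PL sense.

\begin{theorem}[Knot groups in every dimension]\label{thm:higher}
Let \(P\) and \(Q\) be affinely spanning configurations in \(\R^d\) with the
same order type.  Let \(\Sigma\) be a closed triangulated \((d-2)\)-manifold
such that \(\Sigma_P\) is embedded and locally flat.  Then there is an
isomorphism
\[
    \pi_1(S^d\setminus\Sigma_P)\cong\pi_1(S^d\setminus\Sigma_Q)
\]
under which the two complements have isomorphic cohomology with every system of
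local coefficients.  If \(\Sigma\) is a sphere and both realizations are locally
flat, then one is topologically unknotted if and only if the other is.
\end{theorem}

\begin{proof}
We extend the configurations so that edge loops generate \(G\).  Choose a height
function \(\ell\) that separates the vertices of \(\Sigma_P\), and a small open
ball \(B_v\) about each vertex \(p_v\).  By local flatness,
\(\pi_1(B_v\setminus\Sigma_P)\) is infinite cyclic and is generated by a
meridian.  Add a generic base point \(p_o\) in the ball about the lowest vertex.

For each vertex \(v\), choose a top face \(\sigma=\{i_0,\ldots,i_{d-2}\}\) with
\(i_0=v\), and complete its vectors to a basis by \(a_r\) and \(a_s\).  For
small \(\delta>0\), the convex cone
\[
    \Big\{\textstyle\sum_{i\in\sigma}t_ia_i+xa_r+ya_s:
    \ |x|+|y|<\delta\min_i t_i\Big\}
\]
meets \(Z\) only in \(C_\sigma^\circ\).  By Lemma~\ref{lem:lex}, add four generic
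points using the signed words
\[
    (i_0,\ldots,i_{d-2},\pm r,s),\qquad(i_0,\ldots,i_{d-2},\pm s,r).
\]
For small \(\varepsilon\) they lie in this cone and in \(B_v\), and their
coordinates \((x,y)\) point nearly along the four half-axes.  They thus span a
quadrilateral that is a meridian in \(B_v\).  Join one of its corners to \(p_o\)
by a segment, which misses \(\Sigma_P\) by genericity.  This gives a based edge
loop \(\gamma_v\).  If the quadrilateral is close enough to \(p_v\), then
\(\gamma_v\) lies in \(\{\ell<\ell(p_v)\}\cup B_v\).

Sweep upward.  By stratified Morse theory \cite{GoreskyMacPherson}, the homotopy
type of the complement below the current level changes only at a vertex.  Just
above \(p_v\) it is that of the complement in \(\{\ell<\ell(p_v)\}\cup B_v\).
The two pieces of this complement have connected intersection, since \(\Sigma\)
has codimension two.  By van Kampen's theorem, passing \(p_v\) adds at most the
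generator \(\gamma_v\).  So the \(\gamma_v\) generate \(G\).

Apply Theorem~\ref{thm:transfer} to the extended configurations with \(k=\Z\).
Part (b) gives \(\theta(G)\subset G'\).  The set \(\theta(G)\) spans
\(\Z[G']\), and \(G'\) is a basis, so \(\theta(G)=G'\).  Part (a) gives the
statement about cohomology.

For the last assertion we use the unknotting theorem: a locally flat
\((d-2)\)-sphere in \(S^d\) is topologically unknotted exactly when its
complement has the homotopy type of a circle.  This follows from Dehn's lemma
for \(d=3\), from \cite[Section 11.7]{FreedmanQuinn} for \(d=4\), and from
\cite{Stallings} for \(d\ge5\).

Suppose \(Y\simeq S^1\).  Then \(G'\cong\Z\), and \(H^m(Y';L)=0\) for all
\(m\ge2\) and all \(L\).  If \(\pi_m=\pi_m(Y')\) were the first nonzero higher
homotopy group, the map
\[
    H^m(Y';\pi_m)\longrightarrow\Hom_{\Z[G']}(\pi_m,\pi_m)
\]
would be onto, because \(\Z\) has cohomological dimension one.  This is a
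contradiction, so \(Y'\simeq S^1\).  The converse follows by symmetry.
\end{proof}

\section{Proof boundary and further directions}

The sheaf-theoretic inputs are the facts listed in Section~\ref{sec:sheaves}.
The remaining inputs are classical theorems, cited where they are used.  The
argument has not been machine-checked.

Theorem~\ref{thm:main} produces an ambient isotopy, and the intermediate graphs
need not be straight.  So it does not say that the two polygons lie in the same
chamber of the space of embedded \(N\)-gons.  Nor does it change the growth
bounds for stick knots in \cite{KolpakovRivin}.  For \(d\ge4\) we obtain the
group and the twisted cohomology, and the isotopy class remains open.

\begin{question}[Higher-dimensional reconstruction]
For \(d\ge4\), does the order type determine the ambient isotopy class of every
embedded straight-line complex in \(\R^d\)?
\end{question}

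The condition in Proposition~\ref{prop:dual} also makes sense for an arrangement
of pseudospheres.  It therefore defines a category of sheaves even when the
oriented matroid has no realization.

\begin{question}[Nonrealizable order types]
Take an acyclic uniform oriented matroid of rank four and a cyclic ordering of
its elements.  Is the resulting category always that of a knot in \(S^3\)?
\end{question}

\end{document}
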